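\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BT}{\mathbb T}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\epsilon}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\cA}{\mathcal A}

\title[Forms of nearly generic border rank]{Finding hay in a planar haystack:\\ explicit ternary forms of nearly generic border rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Border rank, explicit tensors, secant varieties, adjoint curves}

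\begin{document}

\begin{abstract}
For every $\ep>0$ we give a sequence of ternary forms, computable in time polynomial in the degree $d$, whose border rank is at least $1-\ep$ times that of a general form for all large $d$. The known flattenings reach three quarters of the generic value. The proof deforms a plane curve that is singular along a hypothetical decomposition.
\end{abstract}

\maketitle

\section{Introduction}

Counting parameters shows that most objects of algebraic complexity theory are hard, but it names none of them. Naming one is known as finding \emph{hay in a haystack}. For border rank, the task is to print, in polynomial time, tensors whose border rank is close to that of a general tensor of the same format. We carry this out for ternary forms.

The \emph{rank} of $F\in S^d\BC^3$ is the least $r$ such that $F$ is a sum of $r$ powers of linear forms. Its \emph{border rank} $\ur(F)$ is the least $r$ such that $F$ is a limit of forms of rank at most $r$. For $d\ge5$ a general form has border rank $\lceil (d+1)(d+2)/6\rceil$, and no form has more \cite{AH}.

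In $\BC^m\ot\BC^m\ot\BC^m$ the generic border rank is about $m^2/3$ \cite{Lickteig}. Landsberg and Micha{\l}ek found explicit tensors of border rank $2.02m$ \cite{LM}, and Lovitz raised this to $3m-o(m)$ \cite{Lovitz}. To our knowledge, explicit sequences of nearly generic border rank have been known only in formats where a flattening certifies that value. Examples are matrices, binary forms and $\BC^3\ot\BC^m\ot\BC^m$ \cite{Strassen}. Among forms, the known flattenings first fall short in three variables. Catalecticants \cite{IK} and the Young flattenings of \cite{LO} give $d^2/8+O(d)$, and we know of no better bound for an explicit sequence. Ternary monomials can have rank about $d^2/4$ \cite{CCG}, but their border rank is at most $(d/3+1)^2$ \cite{LT}. Tensors of nearly generic border rank can be obtained from number fields of exponential degree \cite{Narayanan}, but these are not computable in polynomial time.

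For $L\ge1$ and $i\in\BZ$ put
\begin{equation}\label{hdef}
h_L(i)=\max_{b\in\BZ}\Big(bi-L\,\frac{b(b+1)}2\Big).
\end{equation}
This is the convex function that vanishes on $[0,L]$ and has slope $b$ on $[bL,(b+1)L]$. We prove:

\begin{theorem}\label{mainthm}
For every $\ep>0$ there are an integer $L$ and integers $p_{ij}$, depending only on $i$ and $j$ modulo $L$, such that the forms
\begin{equation}\label{Fd}
F_d=\sum_{i+j\le d}\binom{d}{i,\,j,\,d-i-j}\,p_{ij}\,2^{d^2(h_L(i)+h_L(j))}\,X^iY^jZ^{d-i-j}
\end{equation}
satisfy
$$
\ur(F_d)\ \ge\ (1-\ep)\Big\lceil\frac{(d+1)(d+2)}6\Big\rceil
$$
for all sufficiently large $d$. The sequence $(F_d)$ is explicit in the sense of Definition \ref{explicitdef}.
\end{theorem}

The array $(p_{ij})$ is a fixed finite table, which can be computed from $\ep$ by Lemma \ref{goodlemma}.

The triangle of exponents in \eqref{Fd} may be replaced by any convex polygon $P$, that is, the Veronese surface by any toric surface. Write $\BC[P]$ for the span of the monomials $x^iy^j$ with $(i,j)\in P\cap\BZ^2$. The border rank of a functional on $\BC[P]$ is defined in \S\ref{background}.

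\begin{theorem}\label{polythm}
Let $m\ge2$, $n=m^2$ and $L=(m+1)^2$. There are an $L$-periodic array of integers $p_{ij}$ and a number $d_0$ with the following property. Let $d\ge d_0$, let $P\subset[0,d]^2$ be a convex polygon, and let $\nu(P)$ be the number of $a\in\BZ^2$ with $La+[0,L]^2\subset P$. Then the functional $F_P\in\BC[P]^*$ given by
$$
F_P(x^iy^j)=p_{ij}\,2^{d^2(h_L(i)+h_L(j))}
$$
satisfies $\ur(F_P)\ge n^2\nu(P)/3$.
\end{theorem}

For rectangles this gives explicit elements of $S^{d_1}\BC^2\ot S^{d_2}\BC^2$ of border rank at least $(1-\ep)d_1d_2/3$, once $d_1$ and $d_2$ are large.

These results have two limits. They do not improve the bounds for $\BC^m\ot\BC^m\ot\BC^m$, since the proof works only on surfaces (Remark \ref{higher}). Also, $d_0$ comes from a compactness argument and we give no value for it. The algorithm that prints $F_d$ does not need one.

\section{Background}\label{background}

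Write $\BT=(\BC^*)^2$, $z=(x,y)$ and $z^\alpha=x^{\alpha_1}y^{\alpha_2}$. A Laurent polynomial $f=\sum f_\alpha z^\alpha$ has Newton polygon $\Newt(f)$. For $F\in\BC[P]^*$, let $\ur(F)$ be the least $r$ such that $F$ is a limit of linear combinations of $r$ evaluations $f\mapsto f(z)$, $z\in\BT$.

Let $P_d$ be the triangle $i,j\ge0$, $i+j\le d$. Identify $F\in\BC[P_d]^*$ with the form
$$
\sum\binom d{i,\,j,\,d-i-j}F(x^iy^j)\,X^iY^jZ^{d-i-j}.
$$
Evaluation at $(x,y)$ becomes $(xX+yY+Z)^d$. Multiples of these powers are dense among all $d$-th powers, so the two notions of border rank agree.

A \emph{singular point} of a Laurent polynomial $G$ is a point of $\BT$ where $G$, $G_x$ and $G_y$ vanish. Such points are the reason for the factor $1/3$. Suppose that $F$ is a combination of evaluations at a set $W$ of fewer than $\frac13\dim\BC[P]$ points. As in Terracini's lemma, some nonzero $G\in\BC[P]$ is singular along $W$. If $G$ moves in a family that keeps these singular points, then its velocity vanishes on $W$ and is killed by $F$. By Bertini's theorem, a general $F$ cannot kill all such velocities.

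Our $F$ is not general. However, the convex growth of its coefficients concentrates $G$ on a square of exponents of bounded size. On that square a general array can be found by exhaustive search. What remains is to lift a deformation of the limit curve back to $G$. In the plane, first order deformations preserving the genus correspond to adjoint curves, that is, to holomorphic differentials on the normalization. This goes back to Severi; see \cite{DH}. We construct the differentials with the following theorem.

\begin{theorem}[H\"ormander \cite{Hormander}; see {\cite[Ch.~VIII, Thm.~6.1]{Demailly}}]\label{hormander}
Let $\Sigma$ be a finite unramified covering of the complement of a finite subset of $\BC$, with local coordinate $x$ and area element $dA$. Let $\Phi$ be a smooth real function on $\Sigma$ with $\Phi_{x\bar x}>0$, and let $w$ be a smooth function for which the right side below is finite. Then there is a smooth $v$ with $v_{\bar x}=w$ and
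$$
\int_\Sigma|v|^2e^{-\Phi}\,dA\le\int_\Sigma\frac{|w|^2}{\Phi_{x\bar x}}\,e^{-\Phi}\,dA.
$$
\end{theorem}

Degeneration along a convex piecewise linear function is Viro's patchworking \cite{Viro}, which Shustin developed for singular curves \cite{Shustin}. Draisma used such weights to compute dimensions of secant varieties \cite{Draisma}. Repeating a finite table periodically is taken from \cite{LM}.

\section{Explicit forms}

\begin{definition}\label{explicitdef}
A sequence of forms $F_d\in S^d\BC^3$ with integer coefficients is \emph{explicit} if a deterministic algorithm prints the coefficients of $F_d$ in binary in time polynomial in $d$.
\end{definition}

This is the notion used in \cite{LM,Lovitz}. Since $0\le h_L(i)\le i^2$ for $i\ge0$, the coefficients in \eqref{Fd} have $O(d^4)$ bits. Hence $(F_d)$ is explicit for any fixed periodic array of integers.

From now on fix $m\ge2$ and put
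$$
n=m^2,\qquad L=(m+1)^2,\qquad Q=[0,n]^2,\qquad \Gamma=\{1,\dots,2m\}^2,\qquad t=2^{d^2}.
$$
For $\alpha\in\BZ^2$ write $h_L(\alpha)=h_L(\alpha_1)+h_L(\alpha_2)$, and similarly for $h_n$. Shifting $b$ in \eqref{hdef} gives
\begin{equation}\label{shift}
h_L(La+\beta)=h_L(La)+a\cdot\beta+h_L(\beta)\qquad(a,\beta\in\BZ^2),
\end{equation}
and the same holds with $n$ in place of $L$. Taking $b=0,\pm1$ shows that $h_n(i)$ is at least the distance from $i$ to $[0,n]$.

We now state the condition on the array. For $0\ne g\in\BC[Q]$ and $x\in\BC^*$ with $g(x,\cdot)\not\equiv0$, let $Y_g(x)$ be the set of distinct nonzero roots of $g(x,\cdot)$.

\begin{definition}\label{admdef}
A polynomial $f\in\BC[Q]$ is \emph{admissible} for $g$ if there is $c\in\BC$ such that, for all but finitely many $x$,
\begin{equation}\label{partial}
\frac{f(x,y)}{g(x,y)}=c+\sum_{\eta\in Y_g(x)}\theta(x,\eta)\,\frac{\eta}{y-\eta},
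\end{equation}
where the numbers $\theta(x,\eta)$ satisfy
\begin{equation}\label{growth}
\begin{aligned}
\theta(x,\eta)&=O(|x-x_0|^{-1+1/n})&&\text{as }x\to x_0,\text{ for every }x_0\in\BC^*,\\
\theta(x,\eta)&=O(1)&&\text{as }x\to0\text{ and as }x\to\infty.
\end{aligned}
\end{equation}
\end{definition}

For example, $g$ is admissible for itself. For an $L$-periodic array $p$ and a Laurent polynomial $f$, put $\varphi_p(f)=\sum p_\alpha f_\alpha$.

\begin{definition}
The array $p$ is \emph{good} if for every nonzero $g\in\BC[Q]$ there are an admissible $f$ and $\gamma\in\Gamma$ with $\varphi_p(z^\gamma f)\ne0$.
\end{definition}

\begin{lemma}\label{goodlemma}
A good array of integers exists, and one can be computed from $m$.
\end{lemma}

The proof is in \S\ref{goodsect}. We will show that Theorem \ref{polythm} holds for every good array.

\section{Outline of the proof}

Fix a good array $p$, and suppose that no $d_0$ exists. Then for infinitely many $d$ there is a convex polygon $P\subset[0,d]^2$ with $3\,\ur(F_P)<n^2\nu(P)$. All limits below are taken along these $d$, and we omit $d$ from the notation.

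\medskip
\noindent\textbf{Set up.} Choose $W_0\subset\BT$ with $3|W_0|<n^2\nu(P)$, and a combination $\tilde F$ of evaluations at $W_0$ such that
$$
|\tilde F(z^\alpha)-F_P(z^\alpha)|\le1/d\qquad\text{for all }\alpha\in P\cap\BZ^2.
$$
Let $\cA$ be the set of $a$ counted by $\nu(P)$. The squares $na+[0,n-1]^2$, $a\in\cA$, contain $n^2\nu(P)$ lattice points in total. So some nonzero $G^0$ with exponents in these squares is singular along $W_0$.

Choose $a\in\cA$ whose square contains an exponent maximizing $|G^0_\alpha|\,t^{h_n(\alpha)}$. Put $P'=P-La$, and
$$
G(x,y)=\lambda\,z^{-na}\,G^0(t^{a_1}x,t^{a_2}y),\qquad W=\{(t^{-a_1}x,t^{-a_2}y):(x,y)\in W_0\}.
$$
Then $G$ is singular along $W$. By \eqref{shift} we can choose the constant $\lambda$ so that
\begin{equation}\label{Gbound}
|G_\beta|\le t^{-h_n(\beta)}\ \text{ for all }\beta,\qquad \max_{\beta\in Q}|G_\beta|=1.
\end{equation}
After passing to a subsequence, the $G_\beta$ with $\beta\in Q$ converge to the coefficients of a nonzero $g\in\BC[Q]$.

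Every exponent of $G$ lies in $n(a'-a)+[0,n]^2$ for some $a'\in\cA$. Hence $\Newt(G)\subset\frac nLP'$, and in particular $\Newt(G)\subset[-d,d]^2$. Also $[0,L]^2\subset P'$ and $L-n=2m+1$. By convexity,
\begin{equation}\label{room}
\Newt(G)+[0,2m+1]^2\subset P'.
\end{equation}

Finally, for $s\in\BC[P']$ put $F'(s)=t^{-h_L(La)}\,\tilde F\big(z^{La}s(t^{-a_1}x,t^{-a_2}y)\big)$. Then $F'(s)=0$ whenever $s$ vanishes on $W$. By \eqref{shift} and periodicity,
\begin{equation}\label{Fprime}
F'(z^\beta)=(p_\beta+e_\beta)\,t^{h_L(\beta)},\qquad |e_\beta|\le1/d.
\end{equation}

\medskip
We need two lemmas. For $i\in\BZ$ and $\beta\in\BZ^2$ define
$$
u(i)=\max_{b\in\BZ}\Big(bi-n\frac{b(b+1)}2-\frac{|b|}2\Big),\qquad u(\beta)=u(\beta_1)+u(\beta_2).
$$

\begin{lemma}\label{lift}
Let $G$ and $g$ be as above, let $f$ be admissible for $g$, and let $\delta>0$. There is a constant $K$ such that for all large $d$ there is a Laurent polynomial $s$ with the following properties:
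\begin{enumerate}
\item $s$ vanishes at every singular point of $G$;
\item $\Newt(s)\subset\Newt(G)+[-1,1]^2$;
\item $|s_\beta|\le K^d\,t^{-u(\beta)}$ for all $\beta$;
\item $|s_\beta-f_\beta|\le\delta$ for all $\beta\in[-L,L]^2$.
\end{enumerate}
\end{lemma}

This is the main step. It is proved in \S\ref{adjsect}.

\begin{lemma}\label{compare}
If $\gamma\in\Gamma$ and $\beta+\gamma\notin[0,L]^2$, then $h_L(\beta+\gamma)-u(\beta)\le-\frac12$.
\end{lemma}

\begin{proof}
Let $b$ attain the maximum defining $h_L(\beta_k+\gamma_k)$. Using the same $b$ in $u(\beta_k)$ gives
$$
h_L(\beta_k+\gamma_k)-u(\beta_k)\le b\gamma_k+\frac{|b|}2-(2m+1)\frac{b(b+1)}2.
$$
Since $1\le\gamma_k\le2m$, the right side is at most $-|b|/2$ for every $b\in\BZ$. For at least one $k$ we have $\beta_k+\gamma_k\notin[0,L]$, and then $b\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polythm}]
Since $p$ is good, there are an admissible $f$ and $\gamma\in\Gamma$ with $\varphi_p(z^\gamma f)\ne0$. Let $\delta>0$ and take $s$ from Lemma \ref{lift}. By (2) and \eqref{room} we have $z^\gamma s\in\BC[P']$, and by (1) it vanishes on $W$. So \eqref{Fprime} gives
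$$
0=F'(z^\gamma s)=\sum_\beta(p_{\beta+\gamma}+e_{\beta+\gamma})\,t^{h_L(\beta+\gamma)}s_\beta.
$$
There are at most $(d+1)^2$ terms. By (3) and Lemma \ref{compare}, those with $\beta+\gamma\notin[0,L]^2$ contribute $O(d^2K^dt^{-1/2})$, which tends to zero. In the remaining terms $h_L(\beta+\gamma)=0$. The exponents of $z^\gamma f$ lie in $[0,L]^2$, so by (4) these terms sum to $\varphi_p(z^\gamma f)$ up to an error of at most $(L+1)^2\delta\max|p_\alpha|+o(1)$. Letting $d\to\infty$ and then $\delta\to0$ gives $\varphi_p(z^\gamma f)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The form $F_d$ corresponds to $F_{P_d}$, and $\nu(P_d)=\binom{\lfloor d/L\rfloor}2$. By Theorem \ref{polythm},
$$
\ur(F_d)\ge\Big(\frac m{m+1}\Big)^4\,\frac{d^2}6-O(d).
$$
Choose $m$ with $(m/(m+1))^4>1-\ep$.
\end{proof}

The bound exceeds $d^2/8$ asymptotically as soon as $m\ge14$.

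\section{Adjoint curves}\label{adjsect}

In this section we prove Lemma \ref{lift}. For $f=cg$ we may take $s=cG$, because $u\le h_n$. So we may subtract $cg$ from $f$ and assume that $c=0$ in \eqref{partial}. By \eqref{Gbound}, $G\to g$ uniformly on compact subsets of $\BT$. Constants, including implied ones, may depend on $m$, $g$ and $f$, but not on $d$.

\subsection{The weight}

Choose a finite set $B\subset\BC^*$ such that, outside $B$, the identity \eqref{partial} holds, the leading and trailing coefficients of $g$ in $y$ do not vanish, and $|Y_g(x)|$ is constant. Outside $B$ the roots $\eta\in Y_g(x)$ are locally holomorphic in $x$ and have constant multiplicities. The residues $\theta(x,\eta)$ are then locally holomorphic too. Put
$$
\sigma=\log|x|,\qquad d\mu=\frac{dA}{|x|^2},\qquad\kappa=\frac1{2n^2},\qquad
q(x)=\sum_{\eta\in Y_g(x)}|\theta(x,\eta)|^2|\eta|^{2\kappa}.
$$
The coefficients of $g$ in $y$ have degree at most $n$ in $x$. Cauchy's bound for roots gives $|\eta|=O(|x-b|^{-n})$ near $b\in B$, and $|\eta|=O(e^{n|\sigma|})$ near $0$ and $\infty$. With \eqref{growth} this yields
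\begin{equation}\label{qbound}
q=O(|x-b|^{-2+1/n})\ \text{ near }b\in B,\qquad q=O(e^{|\sigma|/n})\ \text{ near }0,\infty.
\end{equation}

Define
$$
\psi(x)=10\log\big(e^{\sigma/20}+e^{-\sigma/20}\big)+\frac1{|B|+1}\sum_{b\in B}\log\big(1+|x-b|^{1/(2n)}\big).
$$
This function is continuous on $\BC^*$ and smooth outside $B$, and each summand is subharmonic. Differentiating gives a constant $c_0>0$ with
\begin{equation}\label{psibound}
\begin{gathered}
\tfrac12|\sigma|\le\psi\le|\sigma|+O(1),\qquad
\psi_{x\bar x}\ge c_0|x|^{-2}e^{-|\sigma|/10},\\
\psi_{x\bar x}\ge c_0|x-b|^{-2+1/(2n)}\ \text{ near }b\in B.
\end{gathered}
\end{equation}
Since $n\ge4$, we have $\int qe^{-\psi}d\mu<\infty$. Fix a closed annulus $\Omega\subset\BC^*\setminus B$, centered at $0$ and with nonempty interior.

\begin{lemma}\label{cutoff}
There are smooth functions $\chi:\BC^*\setminus B\to[0,1]$, compactly supported and equal to $1$ on $\Omega$, for which
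$$
E(\chi)=\int\frac{|\chi_{\bar x}|^2}{\psi_{x\bar x}}\,q\,e^{-\psi}\,d\mu
$$
is arbitrarily small.
\end{lemma}

\begin{proof}
For small $\varrho>0$, let $\chi$ pass from $0$ to $1$ on the annuli $\varrho\le|x-b|\le2\varrho$, with gradient $O(1/\varrho)$. Let it pass from $1$ to $0$ on the two annuli $\log(1/\varrho)\le|\sigma|\le\log(1/\varrho)+1$, with gradient $O(1/|x|)$. By \eqref{qbound} and \eqref{psibound}, an annulus of the first kind contributes
$$
O\big(\varrho^{-2}\cdot\varrho^{2-1/(2n)}\cdot\varrho^{-2+1/n}\cdot\varrho^2\big)=O(\varrho^{1/(2n)}).
$$
One of the second kind contributes $O(\varrho^{1/2-1/10-1/n})$. Both tend to zero with $\varrho$.
\end{proof}

\subsection{From differentials to polynomials}

Let $B_d\supset B$ be a finite set outside which the leading and trailing coefficients of $G$ in $y$ do not vanish and the number of distinct nonzero roots of $G(x,\cdot)$ is constant. Then
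$$
\Sigma=\{(x,\eta)\in\BT:\ x\notin B_d,\ G(x,\eta)=0\}
$$
is an unramified covering of $\BC^*\setminus B_d$ of degree at most $2d$. The multiplicity of $\eta$ as a root of $G(x,\cdot)$ is locally constant on $\Sigma$. For a function $\vartheta$ on $\Sigma$ put
\begin{gather*}
\|\vartheta\|^2=\int_{\BC^*}\sum_\eta|\vartheta(x,\eta)|^2|\eta|^{2\kappa}e^{-\psi(x)}\,d\mu,\\
s[\vartheta](x,y)=\sum_\eta\vartheta(x,\eta)\,\frac{G(x,y)\,\eta}{y-\eta}=\sum_is_i(x)y^i,
\end{gather*}
where $\eta$ runs over the fiber of $\Sigma$ at $x$. The last sum is finite, because $G(x,\eta)=0$.

For a Laurent polynomial $R=\sum R_iy^i$ and $\rho>0$, write $|R|_\rho=\sum|R_i|\rho^i$. Define $|G|_\rho$ for $\rho\in\BR_{>0}^2$ in the same way. We claim that
\begin{equation}\label{kernel}
|s_i(x)|\,\rho^i\le\rho^{-\kappa}\,|G(x,\cdot)|_\rho
\Big(\sum_\eta|\vartheta(x,\eta)|^2|\eta|^{2\kappa}\Big)^{1/2}
\Big(\sum_\eta\min\Big(\frac{|\eta|}\rho,\frac\rho{|\eta|}\Big)^{2\kappa}\Big)^{1/2}.
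\end{equation}
Indeed, let $R=G(x,\cdot)$ and let $r_i$ be the coefficient of $y^i$ in $R(y)\eta/(y-\eta)$. Expanding inside and outside the circle $|y|=|\eta|$ gives
$$
r_i=-\sum_{k\ge0}R_{i-k}\,\eta^{-k}=\sum_{k\ge1}R_{i+k}\,\eta^k.
$$
The first formula for $|\eta|\ge\rho$ and the second for $|\eta|\le\rho$ show that
$$
|r_i|\rho^i\le|R|_\rho\min\Big(1,\frac{|\eta|}\rho\Big)\le|R|_\rho\Big(\frac{|\eta|}\rho\Big)^\kappa\min\Big(\frac{|\eta|}\rho,\frac\rho{|\eta|}\Big)^\kappa.
$$
Now \eqref{kernel} follows from the Cauchy--Schwarz inequality.

\begin{lemma}\label{adjoint}
Let $\vartheta$ be holomorphic on $\Sigma$ with $\|\vartheta\|<\infty$. Then $s=s[\vartheta]$ is a Laurent polynomial satisfying (1) and (2) of Lemma \ref{lift}. Moreover $|s_\beta|\le K_0^d\,\|\vartheta\|\,t^{-u(\beta)}$ for a constant $K_0$.
\end{lemma}

\begin{proof}
Each $s_i$ is holomorphic outside $B_d$. By \eqref{kernel} it is locally square integrable on $\BC^*$, so it is holomorphic on $\BC^*$. Let $s_\beta$ be the coefficient of $x^{\beta_1}$ in $s_{\beta_2}$. It equals the $\mu$-average of $x^{-\beta_1}s_{\beta_2}(x)$ over any annulus $\rho_1\le|x|\le2\rho_1$. Apply \eqref{kernel} with $\rho=\rho_2$, bound its last factor by $\sqrt{2d}$, and use $\psi\le|\sigma|+O(1)$. For all $\rho\in\BR^2_{>0}$ we obtain
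\begin{equation}\label{coef}
|s_\beta|\,\rho^\beta\le C\,2^{d+|\beta_1|}\sqrt d\ \|\vartheta\|\ |G|_\rho\prod_{k=1}^2\max(\rho_k,\rho_k^{-1})^{1/2}.
\end{equation}

Suppose $\beta\notin\Newt(G)+[-\frac12,\frac12]^2$. Choose $\xi\in\BR^2$ with
$$
\xi\cdot\beta>\max_{\alpha\in\Newt(G)}\xi\cdot\alpha+\tfrac12(|\xi_1|+|\xi_2|).
$$
Taking $\rho_k=e^{\tau\xi_k}$ and $\tau\to\infty$ in \eqref{coef} gives $s_\beta=0$. This proves (2), and shows that only $|\beta_1|\le d$ occurs.

Next take $\rho_k=t^{b_k}$ with $b\in\BZ^2$. By \eqref{Gbound} and \eqref{hdef},
$$
|G|_\rho\le(2d+1)^2\,t^{\,n\sum_kb_k(b_k+1)/2}.
$$
Inserting this in \eqref{coef} and optimizing over $b$ gives the stated bound on $s_\beta$.

It remains to prove (1). Let $z_0=(x_0,y_0)$ be a singular point of $G$. There are three cases.

Suppose that $x-x_0$ divides $G$. The first paragraph, applied to $G/(x-x_0)$ on the same $\Sigma$, shows that $s/(x-x_0)$ is holomorphic on $\BT$. So $s(z_0)=0$.

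Suppose that $x-x_0$ does not divide $G$, and that a multiple component of $\{G=0\}$ passes through $z_0$. At the points of $\Sigma$ on this component, every summand of $s[\vartheta]$ vanishes. So $s$ vanishes on the component.

In the remaining case all components through $z_0$ are simple, and $x$ is nonconstant on each of them. Parametrize one branch at $z_0$ by a disc. On the punctured disc we have $s=\vartheta\,\eta\,G_y$. If $s(z_0)\ne0$, then $\|\vartheta\|<\infty$ implies that the meromorphic form $dx/G_y$ is square integrable on the disc, hence has no pole. Let $\ell\ge1$ be the smaller of the orders of $x-x_0$ and $y-y_0$ along the branch. Since $G_x$ and $G_y$ vanish at $z_0$, both have order at least $\ell$. If $x-x_0$ has order $\ell$, then $dx/G_y$ has order at most $-1$. Otherwise $y-y_0$ has order $\ell$, and $dx/G_y=-dy/G_x$ again has order at most $-1$. So $s(z_0)=0$.
\end{proof}

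\subsection{Counting roots}

For property (4) we need a bound on the last factor of \eqref{kernel} that does not grow with $d$.

\begin{lemma}\label{roots}
For large $d$ and all $x\in\Omega\setminus B_d$ we have $\sum_\eta\min(|\eta|,|\eta|^{-1})^{2\kappa}\le2n+2$.
\end{lemma}

\begin{proof}
Put $T=\log t=d^2\log2$, and let $M(\tau)$ be the mean of $\log|G(x,y)|$ over the circle $|y|=e^\tau$. By Jensen's formula,
$$
M(T)+M(-T)-2M(0)=\sum_\eta\max\big(0,\,T-\big|\log|\eta|\big|\big),
$$
where the roots are counted with multiplicity. Since $i-h_n(i)\le n$ and $-i-h_n(i)\le0$, the bound \eqref{Gbound} gives $M(T)\le nT+O(d)$ and $M(-T)\le O(d)$.

By Vi\`ete's formulas, every coefficient of $G(x,\cdot)$ has modulus at most $2^{2d}e^{M(0)}$. The largest coefficient is bounded below on $\Omega$, because $G\to g$ and $g(x,\cdot)\not\equiv0$ there. Hence $M(0)\ge-O(d)$.

It follows that at most $2n+o(1)$ roots satisfy $|\log|\eta||\le T/2$. The other roots contribute at most $2d\,t^{-\kappa}=o(1)$ to the sum.
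\end{proof}

\subsection{Proof of Lemma \ref{lift}}

For any function $\vartheta$ on $\Sigma$ with $\|\vartheta\|<\infty$, let $\langle\vartheta\rangle_\beta$ be the $\mu$-average over $\Omega$ of $x^{-\beta_1}s_{\beta_2}(x)$, where the $s_i$ are the coefficients of $s[\vartheta]$. This is linear in $\vartheta$. For holomorphic $\vartheta$ it is the coefficient $s[\vartheta]_\beta$. The quantities $|G(x,\cdot)|_1$ are bounded on $\Omega$, uniformly in $d$. So \eqref{kernel} with $\rho=1$ and Lemma \ref{roots} give a constant $C_1$ such that, for large $d$,
\begin{equation}\label{bounded}
|\langle\vartheta\rangle_\beta|\le C_1\|\vartheta\|\qquad(\beta\in[-L,L]^2).
\end{equation}
By Lemma \ref{cutoff}, fix $\chi$ with $C_1\sqrt{2E(\chi)}\le\delta/2$.

We first transport $\theta$ to $\Sigma$. Let $N\subset\BC^*\setminus B$ be a compact neighborhood of the support of $\chi$. Choose $\iota>0$ such that, for $x\in N$, the points of $Y_g(x)\cup\{0\}$ are at mutual distance at least $3\iota$. Let $\eta\in Y_g(x)$ have multiplicity $k(\eta)$. By Rouch\'e's theorem, for large $d$ and all $x\in N$, the disc $|y-\eta|<\iota$ contains exactly $k(\eta)$ roots of $G(x,\cdot)$, counted with multiplicity, and its boundary contains none. These roots tend to $\eta$ uniformly on $N$. For $(x,\eta')\in\Sigma$, let $k'(\eta')$ be the multiplicity of $\eta'$, and set
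$$
\tilde\vartheta(x,\eta')=
\begin{cases}
\chi(x)\,\theta(x,\eta)\,\dfrac{k'(\eta')}{k(\eta)}&\text{if }x\in N\text{ and }|\eta'-\eta|<\iota\text{ for some }\eta\in Y_g(x),\\[2mm]
0&\text{otherwise.}
\end{cases}
$$
This function is smooth on $\Sigma$, and its $\bar x$-derivative is obtained by replacing $\chi$ with $\chi_{\bar x}$. For each $\eta$ the ratios $k'(\eta')/k(\eta)$ sum to $1$, and $|\eta'|\le2|\eta|$. Therefore
$$
\|\tilde\vartheta\|^2\le2\int qe^{-\psi}d\mu,\qquad
\big\|\tilde\vartheta_{\bar x}\,\psi_{x\bar x}^{-1/2}\big\|^2\le2E(\chi).
$$

Apply Theorem \ref{hormander} with $w=\tilde\vartheta_{\bar x}$ and $\Phi=\psi+\log|x|^2-2\kappa\log|\eta'|$. The last two terms are harmonic on $\Sigma$, so $\Phi_{x\bar x}=\psi_{x\bar x}>0$. We obtain $v$ with $\|v\|^2\le2E(\chi)$ such that $\vartheta=\tilde\vartheta-v$ is holomorphic. Since $\|\vartheta\|$ is bounded independently of $d$, Lemma \ref{adjoint} shows that $s=s[\vartheta]$ satisfies (1), (2) and (3).

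Finally, $\chi=1$ on $\Omega$. For $x\in\Omega\setminus B_d$ and $y$ on a fixed large circle, we have uniformly
$$
s[\tilde\vartheta](x,y)\ \longrightarrow\ g(x,y)\sum_{\eta\in Y_g(x)}\theta(x,\eta)\frac\eta{y-\eta}=f(x,y).
$$
Hence $\langle\tilde\vartheta\rangle_\beta\to f_\beta$. For $\beta\in[-L,L]^2$, the bound \eqref{bounded} now gives
$$
|s_\beta-f_\beta|\le|\langle\tilde\vartheta\rangle_\beta-f_\beta|+C_1\|v\|\le o(1)+\delta/2,
$$
which proves (4). \qed

\begin{remark}\label{higher}
The last case in the proof of Lemma \ref{adjoint} says that adjoint curves pass through every singular point of a plane curve. An ordinary double point of a hypersurface of dimension at least two imposes no condition on adjoints. This is why the argument does not apply to forms in four or more variables.
\end{remark}

\section{Proof of Lemma \ref{goodlemma}}\label{goodsect}

For $f\in\BC[Q]$ and $\gamma\in\Gamma$, the exponents of $z^\gamma f$ lie in $I=\{1,\dots,L-1\}^2$. So goodness depends only on $(p_\alpha)_{\alpha\in I}$, and we set the other entries of a period equal to zero. We first treat generic arrays, by a form of Bertini's theorem phrased with derivations.

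\begin{lemma}\label{generic}
If the numbers $p_\alpha$, $\alpha\in I$, are algebraically independent over $\BQ$, then $p$ is good.
\end{lemma}

\begin{proof}
Let $0\ne g\in\BC[Q]$. Since $g$ is admissible for itself, we may assume that $\varphi_p(z^\gamma g)=0$ for all $\gamma\in\Gamma$.

The leading and trailing coefficients of $g$ in $y$ are polynomials in $x$, with at most $2n$ roots in total. Let $\mathbb K\subset\BC$ be the field generated by these roots. At least $|I|-2n$ of the $p_\alpha$ are algebraically independent over $\mathbb K$. Any values prescribed on them extend to a derivation $\partial$ of $\BC$ that vanishes on $\mathbb K$. So the vectors $(\partial p_\alpha)_{\alpha\in I}$ form a subspace of $\BC^I$ of codimension at most $2n$.

The $4n$ polynomials $z^\gamma g$, $\gamma\in\Gamma$, are linearly independent. Hence there are $\partial$ and $\gamma$ with $\sum_\alpha(\partial p_\alpha)(z^\gamma g)_\alpha\ne0$. Let $f=\partial g$, with $\partial$ applied to the coefficients. Applying $\partial$ to the equation $\varphi_p(z^\gamma g)=0$ gives $\varphi_p(z^\gamma f)\ne0$.

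It remains to show that $f$ is admissible. Extend $\partial$ to $\BC(x)$ by $\partial x=0$, and then uniquely to the algebraic closure of $\BC(x)$. Factor $g=A(x)\,y^j\prod_i(y-\eta_i)^{k_i}$ with distinct nonzero $\eta_i$. The roots of $A$ lie in $\mathbb K$, so $\partial A/A$ is a constant $c$. Therefore
$$
\frac fg=c+\sum_i\theta_i\,\frac{\eta_i}{y-\eta_i},\qquad\theta_i=-k_i\,\frac{\partial\eta_i}{\eta_i}.
$$
This identity of algebraic functions gives \eqref{partial} for all but finitely many $x$.

To check \eqref{growth} at $x_0\in\BC^*$, expand algebraic functions as Puiseux series in $\xi=x-x_0$. Let $\partial_0$ apply $\partial$ to the coefficients of such a series. Then $\partial_0-(\partial x_0)\frac d{d\xi}$ is a derivation that agrees with $\partial$ on $\BC$ and kills $x$. By uniqueness it agrees with $\partial$ on all algebraic functions. Thus
$$
\frac{\partial\eta_i}{\eta_i}=\frac{\partial_0\eta_i}{\eta_i}-(\partial x_0)\,\frac{d\eta_i/d\xi}{\eta_i}.
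$$
The first term has order at least $0$. If $\eta_i$ has nonzero order, then $x_0$ is a root of the leading or the trailing coefficient, so $\partial x_0=0$ and the second term vanishes. If $\eta_i$ has order $0$, then it is a power series in $\xi^{1/\ell}$ for some $\ell\le n$, so the second term has order at least $-1+1/n$.

At $0$ and $\infty$ take $\xi=x$ and $\xi=1/x$ respectively. There $\partial=\partial_0$, so $\theta_i$ has order at least $0$. The Puiseux series of the algebraic functions $\theta_i$ converge, and \eqref{growth} follows.
\end{proof}

Goodness of $p\in\BR^I$ is expressed by a first order formula over the ordered field $\BR$ with rational coefficients. Indeed, $Y_g(x)$ has at most $n$ elements. The words ``for all but finitely many $x$'' mean ``on a punctured neighborhood of every point of $\mathbb P^1$''. The bounds \eqref{growth} become polynomial inequalities after taking $2n$-th powers.

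By the Tarski--Seidenberg theorem \cite{BPR}, the set of good $p$ is described by finitely many sign conditions on nonzero polynomials with rational coefficients, and these can be computed from $m$. None of these polynomials vanishes at a real point with algebraically independent coordinates. By Lemma \ref{generic}, the set of good arrays therefore contains a neighborhood of such a point, and hence a rational point. Goodness is invariant under nonzero scaling, so there is a good array of integers. It is found by testing integer arrays in turn. \qed

\end{document}
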